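\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[linesnumbered,ruled]{algorithm2e}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\rank}{\mathrm{rank}}
\newcommand{\spn}{\mathrm{span}}
\newcommand{\Rounds}{\mathsf{Rounds}}

\title{A $\Theta((n/\log n)^{1/3})$ Round Bound for Matroid Bases,\\ and the Optimal Tradeoff with Rank and Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
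We determine how many adaptive rounds are needed to find a basis of an $n$-element matroid when each round consists of polynomially many queries to an \emph{independence oracle}.

Karp, Upfal, and Wigderson (FOCS 1985, JCSS 1988) proved an upper bound of $O(\sqrt n)$ and a lower bound of $\Omega((n/\log n)^{1/3})$. In three recent papers, Khanna, Putterman, and Song lowered the upper bound to $\widetilde O(n^{7/15})$, to $\widetilde O(n^{3/7})$, and finally to $O(n^{1/3}\log^{1/3}n)$.

We close the remaining gap with a randomized algorithm that uses $O((n/\log n)^{1/3})$ rounds. More generally, for every rank $r$ and every budget of $Q\ge n^{C_0}$ queries per round, where $C_0$ is an absolute constant, we show that the round complexity is
\[
\Theta\left(1+\min\left\{\Big(\frac{k\ell^2}{\log Q}\Big)^{1/3},\ \Big(\frac{k\ell}{\log Q}\Big)^{1/2}\right\}\right),
\qquad k=\min\{r,n-r\},\quad \ell=\ln\frac{en}{k}.
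\]
The algorithm does not decompose the matroid. It gradually raises a sampling rate for each element. Its analysis rests on one observation: when a random set is exposed element by element, the absent elements that could have affected its independence can all be deleted together.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

A standard way to measure how well a combinatorial problem parallelizes is to count \emph{adaptive rounds}. The algorithm asks a large batch of questions about its input, reads the answers, and only then prepares the next batch. This paper concerns one of the oldest problems in this model, that of finding a \emph{basis} (a maximal independent set) of a matroid $\M=(E,\I)$ on $n$ elements. Spanning forests of graphs and bases of vector spaces are special cases. Since a general matroid has no short description, the input is an \emph{independence oracle}, which answers whether a given set belongs to $\I$. Karp, Upfal, and Wigderson~\cite{KUW85,KUW88} (KUW) raised the following question.

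\begin{quote}
\emph{If a round may contain polynomially many independence queries, what is the least number of rounds in which a basis of every matroid can be found?}
\end{quote}

KUW placed the answer between $\Omega((n/\log n)^{1/3})$ and $O(\sqrt n)$. Khanna, Putterman, and Song (KPS) improved the upper bound to $\widetilde O(n^{7/15})$~\cite{KPS25}, then to $\widetilde O(n^{3/7})$~\cite{KPS26a}, and most recently to $O(n^{1/3}\log^{1/3}n)$~\cite{KPS26b}. The last paper also shows that partition matroids, from which the lower bound comes, can be solved in $O((n/\log n)^{1/3})$ rounds. It remained open whether general matroids are harder than partition matroids.

\paragraph{Our Contributions.}
We show that they are not.

\begin{theorem}\label{thm:main}
There is a randomized algorithm that makes polynomially many independence queries per round and, on every $n$-element matroid, finds a basis in $O((n/\log n)^{1/3})$ rounds with probability at least $1-2^{-n}$. This number of rounds is optimal up to a constant factor.
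\end{theorem}

The method also gives the optimal dependence on the rank and on the number of queries. Let $\Rounds(n,r,Q)$ be the least number of rounds in which a randomized algorithm with at most $Q$ queries per round finds a basis of every $n$-element matroid of rank $r$ with probability at least $2/3$.

\begin{theorem}\label{thm:tradeoff}
There is an absolute constant $C_0$ for which the following holds. Let $1\le r\le n-1$ and $Q\ge n^{C_0}$, and put $k=\min\{r,n-r\}$ and $\ell=\ln(en/k)$. Then
\[
\Rounds(n,r,Q)=\Theta\left(1+\min\left\{\Big(\frac{k\ell^2}{\log Q}\Big)^{1/3},\ \Big(\frac{k\ell}{\log Q}\Big)^{1/2}\right\}\right),
\]
with absolute implied constants. The algorithm need not know $r$, never outputs a wrong answer, and meets the bound with probability at least $1-2^{-n}$. The lower bound holds for partition matroids.
\end{theorem}

In particular, the worst case over all ranks is $\Theta(1+(n/\log Q)^{1/3})$ for every budget from $n^{C_0}$ to $2^n$. With a polynomial budget, the complexity is $\Theta(\sqrt r)$ for $r\le\log^2 n$, and $\Theta((r\log n)^{1/3})$ for $\log^2n\le r\le n^{0.99}$. The rank-sensitive bound recorded in~\cite{BT25} is $O(\sqrt r\log(n/r))$.

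We do not determine the deterministic complexity for general matroids, or the complexity for budgets below $n^{C_0}$.

\paragraph{Applications.}
The reductions used in~\cite{BT25,KPS26b} turn our algorithm into the following results, which are proved in Appendix~\ref{app:applications}.

\begin{corollary}\label{cor:applications}
With polynomially many independence queries per round:
\begin{enumerate}
\item a maximum-weight basis can be found in $O((n/\log n)^{1/3})$ rounds with high probability;
\item a basis of a linear matroid can be found by a non-uniform deterministic algorithm in $O((n/\log n)^{1/3})$ rounds;
\item a largest common independent set of two matroids can be found in $O(n^{7/9}/\log^{1/9}n)$ rounds with high probability.
\end{enumerate}
The first two bounds are optimal up to constant factors.
\end{corollary}

\subsection{Prior Work}

\paragraph{Contraction and Deletion.}
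As in all the work above, progress takes two forms. We may \emph{contract} an independent set, committing it to the basis. We may also \emph{delete} a redundant set, that is, one spanned by its complement.

\paragraph{The Bounds of KUW.}
The $O(\sqrt n)$ algorithm cuts the ground set into $\sqrt n$ blocks. Either some block is independent, or each block contributes an element to delete. The lower bound hides a random partition whose parts have gradually increasing capacities, so that a round reveals only one part. The reductions of Section~\ref{sec:rank} adapt the block argument, and Section~\ref{sec:lower} adapts the lower bound.

\paragraph{The Algorithms of KPS.}
The algorithms of~\cite{KPS25,KPS26a,KPS26b} repeatedly peel off a set that contains the first circuit of most random orderings. The position of this first circuit moves by about a standard deviation between peeled sets of similar size, which limits the number of peeling rounds. One then contracts a large independent set or deletes elements from the peeled sets. The key step of~\cite{KPS26b} shows that an $\Omega(1/\log n)$ fraction of a suitable peeled set can be deleted in one round. It rests on an entropy argument, showing that a dense set family tends to stay dense when a random $1/\log n$ fraction of the ground set is removed. Section~\ref{sec:bulk} uses this idea of theirs.

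Much faster algorithms exist for special classes. Graphic and regular matroids, for example, need only logarithmically many rounds~\cite{KPS26c,CCZ26}.

\subsection{Our New Algorithm}

One difficulty with peeling is that a set in which every element lies on a likely circuit may contain few redundant elements. A disjoint union of circuits of length $\Theta(\log n)$ is an example. We avoid this difficulty by never setting an element aside unless it is certified to be redundant. We describe the case of polynomially many queries, where $T=\Theta((n/\log n)^{1/3})$ is the target number of rounds.

\paragraph{Raising Rates.}
Each element $j$ has a rate $p_j$, initially zero, which can be raised in $T$ small steps to $1/4$. We maintain that a set sampled with these rates is independent with constant probability. Each step of the algorithm either deletes $\Omega(n/T)$ elements or raises the rates of about half of the elements. After $O(T)$ steps we have deleted $\Omega(n)$ elements or can sample an independent set of size $\Omega(n)$.

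\paragraph{Flagged Elements.}
Let $q$ be the rates after a tentative raise. Expose a $q$-random set $X$ in a fixed order. \emph{Flag} $j$ if the exposed part of $X$, completed at the old rates $p$ on the elements after $j$, has a noticeable chance of being independent and spanning $j$. Flags have two properties.
\begin{enumerate}
\item The flagged elements outside $X$ form a redundant set, since each is spanned by $X$ and by later elements. So we make progress unless there are only $O(n/T)$ flags.
\item Unflagged elements hardly affect independence. If we \emph{slow} the flagged elements to their old rates and sample the others at the new rates, the probability of independence barely drops.
\end{enumerate}
Slowing $O(n/T)$ adaptively chosen elements by one step has a likelihood ratio with second moment $e^{O(n/T^3)}$, which is polynomial for our choice of $T$. Hence polynomially many ordinary samples, all queried in one round, tell us which elements the slowed process is likely to flag. We raise the rates of all the others.

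The principle that a threshold cannot be sharp when few adaptively chosen coordinates decide it comes from the analysis of monotone functions. See the inequality of O'Donnell and Servedio~\cite{OS07}, and the change-of-measure arguments of Dewan and Muirhead~\cite{DM23} in percolation. What the matroid adds is that the number of deciding coordinates is bounded in terms of the number of deletions we can certify.

\paragraph{When Most Elements May Be Flagged.}
The raise is useless if more than half of the elements have a noticeable chance of being flagged. In that case the entropy argument of~\cite{KPS26b} can be adapted to delete $\Omega(n/\log n)$ elements. We only need $\Omega(n/T)$, so the logarithmic loss no longer costs anything.

\paragraph{Organization.}
Section~\ref{sec:raise} analyzes the raising of rates, and Section~\ref{sec:bulk} handles the case in which most elements may be flagged. Section~\ref{sec:algorithm} assembles the algorithm of Theorem~\ref{thm:main}. Section~\ref{sec:rank} proves the upper bound of Theorem~\ref{thm:tradeoff}, and Section~\ref{sec:lower} proves the lower bounds.

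\section{Preliminaries}

\begin{definition}[Matroids, Rank, Span, Nullity]
A \emph{matroid} $\M=(E,\I)$ consists of a finite set $E$ and a nonempty family $\I\subseteq 2^E$ of \emph{independent} sets. The family is closed under taking subsets, and whenever $A,B\in\I$ and $|A|<|B|$, some $j\in B\setminus A$ has $A+j\in\I$. The \emph{rank} of $A\subseteq E$ is the largest size of an independent subset of $A$. We write $\spn(A)=\{j:\rank(A+j)=\rank(A)\}$, and call $\nu(A)=|A|-\rank(A)$ the \emph{nullity} of $A$.
\end{definition}

For $j\notin A$, the difference $\nu(A+j)-\nu(A)$ is $1$ if $j\in\spn(A)$ and $0$ otherwise. Also, $\nu(A)$ is the least number of elements whose removal makes $A$ independent.

\begin{definition}[Deletion, Contraction]
A set $D$ is \emph{redundant} if $D\subseteq\spn(E\setminus D)$. To \emph{delete} it is to restrict $\M$ to $E\setminus D$. To \emph{contract} an independent set $I$ is to pass to the matroid on $E\setminus I$ in which $A$ is independent if and only if $A\cup I\in\I$.
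\end{definition}

Deleting $D$ preserves the rank and lowers the nullity by $|D|$. Contracting $I$ preserves the nullity and lowers the rank by $|I|$. After any sequence of these operations, a query to the remaining matroid is a single query to $\M$, and a basis of it together with the contracted elements is a basis of $\M$. Our algorithms perform only operations that the oracle's answers certify. They are therefore \emph{zero-error}: only the number of rounds is random.

The ground set has a fixed linear order, and $A_{<j}$ and $A_{>j}$ denote the parts of $A$ before and after $j$. For a \emph{rate vector} $p\in[0,1]^E$, we write $A\sim p$ if $A$ contains each $j$ independently with probability $p_j$.

The query budget is expressed by a parameter $L\ge\max\{1,\ln n\}$. A procedure is \emph{within budget} if it makes $e^{O(L)}$ queries per round, with an absolute constant in the exponent. Running $n^{O(1)}$ such procedures in parallel is again within budget. We often use the bound $\sum_{i\le x}\binom ni\le(en/x)^x$, whose right side is increasing for $0<x\le n$.

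\section{Raising the Sampling Rates}\label{sec:raise}

In this section we show when the rates can be raised without creating many dependencies. The outcome is Lemma~\ref{lem:raise}.

\subsection{Parameters and the Potential}\label{sec:parameters}

Until the end of Section~\ref{sec:phase}, we fix a matroid on $n$ elements and reals $L,b$ with
\begin{equation}\label{eq:range}
\max\{1,\ln n\}\le L\le b\le n/1000 .
\end{equation}
Here $b$ is, up to a constant factor, the number of elements we aim to delete. We write $E$ for the set of elements not yet deleted, while $n$ remains the initial size. Define
\begin{gather*}
T=\lceil 3(b/L)^{1/3}\rceil,\qquad s=\lceil b/T\rceil,\qquad \lambda=\ln(en/L),\qquad m=\lceil L/\lambda\rceil,\\
\theta=\frac{m}{4n},\qquad N=\lceil1/\theta\rceil,\qquad N_1=\lceil n^6e^L\rceil .
\end{gather*}
By~\eqref{eq:range}, we have $n\ge1000$, $3\le T\le n$, $\lambda\ge7$, and $1\le m\le L$.

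\begin{claim}\label{clm:parameters}
We have (a) $6s/T^2\le L$, (b) $\sum_{i<m}\binom ni\le e^{2L}$, (c) $\ln(1/\theta)\le2\lambda$, and (d) $n/\lambda\ge b/T$.
\end{claim}

\begin{proof}
For (a), $6s/T^2\le 6b/T^3+6/T^2\le 2L/9+2/3\le L$. For (b), since $m-1<L/\lambda$, the sum is at most $(en\lambda/L)^{L/\lambda}=e^{(L/\lambda)(\lambda+\ln\lambda)}\le e^{2L}$. For (c), $\ln(1/\theta)\le\ln(4n\lambda/L)=\lambda-1+\ln4+\ln\lambda\le2\lambda$. For (d), $\lambda=\ln(en/b)+\ln(b/L)\le n/b+3T\le Tn/b$.
\end{proof}

\begin{definition}[Witnesses and Potential]
Let $f(A)=\min\{\nu(A),m\}$. A set $W$ not containing $j$ is a \textbf{witness} for $j$ if $f(W+j)>f(W)$. The \textbf{potential} of a rate vector $p$ is $\Psi(p)=\E_{A\sim p}[f(A)]$.
\end{definition}

Adding an element raises $f$ by $0$ or $1$, and a witness for $j$ spans $j$. We can evaluate $f(A)$ by querying $A\setminus B$ for all $B\subseteq A$ with $|B|<m$. By Claim~\ref{clm:parameters}(b), this takes at most $e^{2L}$ non-adaptive queries. If $\nu(A)<m$, it also yields a basis of $A$. On a first reading one may think of $m=1$, where $f$ is the indicator of dependence. Larger $m$ is what lets us cover very large budgets.

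Each element has an integer \emph{level} $h_j\in\{0,\dots,T-1\}$. Its current rate and its raised rate are
\[
p_j=\Big(\frac{h_j}{2T}\Big)^2,\qquad q_j=\Big(\frac{h_j+1}{2T}\Big)^2 .
\]
Since $q_j-p_j=(2h_j+1)/(4T^2)$, we have
\begin{equation}\label{eq:rates}
p_j<q_j\le\frac14,\qquad q_j-p_j\le\frac1{2T},\qquad (q_j-p_j)^2\le\frac{q_j}{T^2}.
\end{equation}

\subsection{Flagged Elements}

\begin{definition}[Trial]\label{def:trial}
A \textbf{trial} draws $X\sim q$ and, for each $j\in E$, a \emph{pool} of $N$ sets $Y^{j,1},\dots,Y^{j,N}\sim p$, all independently. An element $j$ is \textbf{flagged} if $X_{<j}\cup Y^{j,i}_{>j}$ is a witness for $j$ for some $i$. Let $D$ be the set of flagged elements outside $X$. The trial \textbf{overflows} if $|D|\ge s$. An element is \textbf{marked} if it is flagged and fewer than $s$ elements of $D$ precede it.
\end{definition}

A trial takes one round and is within budget. Whether $j$ is flagged or marked depends only on $X_{<j}$ and the pools.

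\begin{claim}\label{clm:triangular}
In every trial, $D$ is redundant.
\end{claim}

\begin{proof}
Go through $D$ from its last element to its first. Each $j\in D$ is spanned by $X\cup E_{>j}$. The set $X$ lies in $E\setminus D$. Every element of $E_{>j}$ either lies in $E\setminus D$ or has already been shown to lie in its span. Hence $j\in\spn(E\setminus D)$.
\end{proof}

\subsection{Slowing the Marked Elements}

Next we bound the cost of sampling marked elements at a lower rate. The statement is general because we use it twice.

A \emph{marking rule} decides whether $j$ is marked as a function of $X_{<j}$ and an auxiliary random variable $\Xi$. It may not mark an element that is preceded by $s$ marked elements outside $X$. Given rate vectors $u\le v$, consider two laws for $(X,\Xi)$. Under $P$, the set $X\sim v$ is independent of $\Xi$. Under $P^\circ$, we draw $\Xi$ and then build $X$ in increasing order, including $j$ with probability $u_j$ if it is marked and $v_j$ otherwise.

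\begin{lemma}\label{lem:measure}
Suppose that $u_j\le v_j\le1/3$ and $(v_j-u_j)^2\le\frac43v_j/T^2$ for all $j$. Then the density of $P^\circ$ with respect to $P$ is
\[
\Lambda=\prod_{j\text{ marked},\ j\in X}\frac{u_j}{v_j}\ \prod_{j\text{ marked},\ j\notin X}\frac{1-u_j}{1-v_j},
\]
and $\E_P[\Lambda^2]\le e^L$. Consequently, $P(G)\ge e^{-L}P^\circ(G)^2$ for every event $G$.
\end{lemma}

\begin{proof}
The formula for $\Lambda$ is the chain rule, applied for fixed $\Xi$. Let $\gamma=6/T^2\le1$, so that $1-e^{-\gamma}\ge3/T^2$. Let $\Lambda_j$ be the product of the factors of elements up to $j$, and let $a_j$ count the marked elements up to $j$ that are outside $X$.

We show that $\Lambda_j^2e^{-\gamma a_j}$ is a supermartingale under $P$. An unmarked element leaves it unchanged. A marked element with $v_j=0$ multiplies it by $e^{-\gamma}$. Any other marked element multiplies it, in conditional expectation, by
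\[
\frac{u_j^2}{v_j}+e^{-\gamma}\frac{(1-u_j)^2}{1-v_j}
=1+\frac{(v_j-u_j)^2}{v_j(1-v_j)}-(1-e^{-\gamma})\frac{(1-u_j)^2}{1-v_j}
\le1+\frac2{T^2}-\frac3{T^2}\cdot\frac23=1 .
\]
Since $a_j\le s$ always, $\E_P[\Lambda^2]\le e^{\gamma s}\le e^L$ by Claim~\ref{clm:parameters}(a). Finally, Cauchy--Schwarz gives $P^\circ(G)^2=\E_P[\Lambda\mathbf 1_G]^2\le e^LP(G)$.
\end{proof}

Definition~\ref{def:trial} is a marking rule in which $\Xi$ is the collection of pools. By~\eqref{eq:rates}, the lemma applies with $(u,v)=(p,q)$. We call the resulting law $P^\circ$ the \textbf{slowed trial}, and set
\[
\sigma_j=P^\circ(j\text{ is marked}),\qquad \rho=P^\circ(\text{the trial overflows}).
\]
The algorithm never runs a slowed trial, since that would take many rounds. It learns about these numbers from ordinary trials, through Lemma~\ref{lem:measure}.

It is convenient to realize the slowed trial using the pools and independent uniform variables $\omega_j\in[0,1]$. Its set $X^\circ$ is built in increasing order by the rule
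\begin{equation}\label{eq:coupling}
j\in X^\circ\iff \omega_j<\begin{cases}p_j&\text{if $j$ is marked,}\\ q_j&\text{otherwise.}\end{cases}
\end{equation}

\subsection{The Cost of a Raise}

\begin{lemma}\label{lem:raise}
Let $S\subseteq E$, and let $p'$ equal $p$ on $S$ and $q$ outside $S$. If $\rho\le1/(4T)$ and $\sigma_j\le\theta$ for every $j\notin S$, then
\[
\Psi(p')\le\Psi(p)+\frac m{2T}.
\]
\end{lemma}

\begin{proof}
Using the same $\omega$ and the same pools, build a second set $X^*$ by rule~\eqref{eq:coupling} with ``flagged'' in place of ``marked'', the flags being computed from $X^*$. We compare the rates $p$, the set $X^*$, the set $X^\circ$, and the rates $p'$ in turn.

\emph{From $p$ to $X^*$.} Number the elements $1,\dots,|E|$, and let $Y\sim p$ be independent of everything else. Consider the hybrids $H_j=X^*_{\le j}\cup Y_{>j}$, which lead from $H_0=Y$ to $H_{|E|}=X^*$. Outside $j$, both $H_{j-1}$ and $H_j$ equal $W_j=X^*_{<j}\cup Y_{>j}$. Condition on $W_j$ and the pools. Then $j\in H_{j-1}$ with probability $p_j$, while $j\in H_j$ with probability $p_j$ if $j$ is flagged and $q_j$ if not. Therefore
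\[
\E f(H_j)-\E f(H_{j-1})=(q_j-p_j)\Pr[\,j\text{ is not flagged and }W_j\text{ is a witness for }j\,].
\]
The set $X^*_{<j}$ is independent of $Y$ and of the pool of $j$. Given $X^*_{<j}$, the set $Y$ and the $N$ sets of that pool each yield a witness independently, with the same probability $w$. The event above thus has conditional probability $w(1-w)^N\le1/N\le\theta$. Summing over $j$ and using~\eqref{eq:rates}, we obtain
\[
\E f(X^*)\le\Psi(p)+\frac{n\theta}{2T}.
\]

\emph{From $X^*$ to $X^\circ$.} If the slowed trial does not overflow, then each of its flagged elements is marked, and $X^\circ=X^*$ by induction along the order. Since $0\le f\le m$, we get $\E f(X^\circ)\le\E f(X^*)+m\rho$.

\emph{From $X^\circ$ to $p'$.} Let $A=\{j:\omega_j<p'_j\}$, so that $A\sim p'$. An element $j$ lies in $A\setminus X^\circ$ only if $j\notin S$, $j$ is marked, and $p_j\le\omega_j<q_j$. Whether $j$ is marked is independent of $\omega_j$. Since $f(A)\le f(X^\circ)+|A\setminus X^\circ|$,
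\[
\Psi(p')\le\E f(X^\circ)+\sum_{j\notin S}\sigma_j(q_j-p_j)\le\E f(X^\circ)+\frac{n\theta}{2T}.
\]

The three increases add up to at most $n\theta/T+m\rho\le m/(4T)+m/(4T)$.
\end{proof}

\section{Bulk Deletion When Most Elements Are Heavy}\label{sec:bulk}

Call $j$ \textbf{heavy} if $\sigma_j\ge\theta/2$. Lemma~\ref{lem:raise} is of little use when most elements are heavy. We show that many elements can then be deleted.

\begin{lemma}\label{lem:bulk}
There is a one-round procedure, within budget, that always returns a redundant set. If more than $n/2$ elements are heavy, then with probability at least $1-n^{-2}$ this set has size at least $b/(1280T)$.
\end{lemma}

Following~\cite{KPS26b}, we set aside a sparse random set $R$ and look for witnesses that avoid it. The difference here is that heaviness refers to the slowed trial, which is not a product distribution. We therefore work with the independent variables $\omega_j$ that drive it.

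\subsection{Conditioning on a Sparse Set}

The next claim is a product-space version of the density preservation theorem of~\cite{KPS26b}. Its proof is the usual argument for Shearer's inequality~\cite{CGFS86}.

\begin{claim}\label{clm:density}
Let $\omega\in[0,1]^E$ be uniform, and let $G$ be an event on the same probability space with $\Pr[G]\ge\beta$. Independently of $(\omega,G)$, let $Z$ contain each element independently with probability $2t$. Put $R=\{i\in Z:\omega_i\ge1/2\}$. If $16t\ln(1/\beta)\le1$, then $\Pr[G\mid R]\ge\beta/2$ with probability at least $1/2$ over $R$.
\end{claim}

\begin{proof}
Let $\xi_i=\mathbf 1[\omega_i\ge1/2]$, and let $\mathsf H$ denote entropy, in nats, under the law conditioned on $G$. Under that law no value of $\xi$ has probability above $2^{-|E|}/\beta$. Hence the numbers $\delta_i=\ln2-\mathsf H(\xi_i\mid\xi_{<i})$ sum to at most $\ln(1/\beta)$. Conditioning does not increase entropy, so every fixed set $z$ satisfies
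\[
|z|\ln2-\mathsf H(\xi_z)\le\sum_{i\in z}\delta_i .
\]
Average over $z=Z$. The right side becomes at most $2t\ln(1/\beta)\le1/8$. The left side becomes the Kullback--Leibler divergence of the law of $(Z,\xi_Z)$ given $G$ from its unconditional law. Since $R$ is a function of $(Z,\xi_Z)$, Pinsker's inequality shows that conditioning on $G$ changes the law of $R$ by at most $1/4$ in total variation.

Let $B$ be the event that $\Pr[G\mid R]<\beta/2$. It is determined by $R$, and Bayes' rule gives $\Pr[B\mid G]\le\Pr[B]/2$. Thus $\Pr[B]/2\le1/4$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:bulk}}

Put $\beta=\theta^2/4$, $t=1/(80\lambda)$, and $\kappa=1/(1-t)\le4/3$. Claim~\ref{clm:parameters}(c) gives $\ln(1/\beta)\le5\lambda$, so $16t\ln(1/\beta)\le1$. Consider the following experiment.

\begin{enumerate}
\item Let $R$ contain each element independently with probability $t$. Define rate vectors $u,v$ that vanish on $R$ and equal $\kappa p,\kappa q$ elsewhere.
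\item Draw $N_1$ independent pairs $(X,Y)$, with $X\sim v$ and $Y\sim u$ independent.
\item Let $D$ consist of those $j\in R$ for which $X_{<j}\cup Y_{>j}$ is a witness for $j$ for some pair.
\end{enumerate}
This takes one round and is within budget. All witnesses avoid $R\supseteq D$, so $D$ is redundant.

\begin{claim}\label{clm:heavy}
If $j$ is heavy, then $\Pr[j\in D]\ge t/4$.
\end{claim}

\begin{proof}
Realize the slowed trial by~\eqref{eq:coupling}, and let $Y^\circ=\{i:\omega_i<p_i\}$. The set $Y^\circ_{>j}$ is independent of $X^\circ_{<j}$, since the latter depends only on $\omega_{<j}$ and the pools. Let $G$ be the event that $X^\circ_{<j}\cup Y^\circ_{>j}$ is a witness for $j$. Each of the $N$ sets in the pool of $j$ yields a witness with probability $\Pr[G]$. A union bound gives $N\Pr[G]\ge\sigma_j\ge\theta/2$. As $N\le2/\theta$, we conclude that $\Pr[G]\ge\beta$.

Generate $R$ from $\omega$ as in Claim~\ref{clm:density}; it then has the law required in step~1. Call $R$ \emph{good} if $\Pr[G\mid R]\ge\beta/2$. By Claim~\ref{clm:density}, this has probability at least $1/2$. The event $G$ does not involve $\omega_j$, so goodness depends only on $R\setminus\{j\}$. Hence, with probability at least $t/2$, the set $R$ is good and contains $j$.

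Fix such an $R$ and condition on it. The variables $\omega_i$ remain independent of each other and of the pools. For $x\le1/2$, the probability that $\omega_i<x$ is now $0$ if $i\in R$ and $\kappa x$ if $i\notin R$. Thus $X^\circ$ follows the law $P^\circ$ of Lemma~\ref{lem:measure} for the rates $(u,v)$, with the same marking rule and with pools still drawn from $p$. Moreover, $Y^\circ_{>j}$ has rates $u$ and is independent of $X^\circ_{<j}$.

By~\eqref{eq:rates} and $\kappa\le4/3$, the pair $(u,v)$ satisfies the hypotheses of Lemma~\ref{lem:measure}. Apply that lemma with $\Xi$ consisting of the pools and an independent set $Y\sim u$. It shows that each pair in step~2 yields a witness for $j$ with probability at least
\[
e^{-L}(\beta/2)^2\ge e^{-L}\,2^{-14}n^{-4}\ge1/N_1 ,
\]
where we used $\theta\ge1/(4n)$. So some pair does so with probability at least $1-1/e\ge1/2$.
\end{proof}

If more than $n/2$ elements are heavy, Claim~\ref{clm:heavy} gives $\E|D|\ge tn/8$. Since $|D|\le n$, it follows that $|D|\ge tn/16$ with probability at least $t/16\ge n^{-2}$. We run $n^3$ independent copies of the experiment in parallel and return the largest $D$. Except with probability $e^{-n}\le n^{-2}$, its size is at least
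\[
\frac{tn}{16}=\frac{n}{1280\lambda}\ge\frac{b}{1280T},
\]
by Claim~\ref{clm:parameters}(d). \qed

\section{An Algorithm with $O((n/\log n)^{1/3})$ Round Complexity}\label{sec:algorithm}

We now combine the two preceding sections into a phase that makes guaranteed progress, and then iterate it.

\subsection{A Phase with Guaranteed Progress}\label{sec:phase}

\begin{theorem}\label{thm:phase}
Under assumption~\eqref{eq:range}, Algorithm~\ref{alg:phase} is within budget, uses $O((b/L)^{1/3})$ rounds, and returns a certified independent set or a certified redundant set. With probability at least $1/2$, it returns an independent set of size at least $n/40$ or a redundant set of size at least $b/1280$.
\end{theorem}

\begin{algorithm}[H]
\caption{Phase$(\M,b,L)$}\label{alg:phase}
Set every level $h_j$ to $0$.\\
\While{fewer than $T$ raises have been made}{
  Run $N_1$ independent trials in one round.\\
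  For each $j$, let $\widehat\sigma_j$ be the average over these trials of $\Lambda\cdot\mathbf 1[j\text{ is marked}]$.\\
  $S\gets\{j\in E:\widehat\sigma_j\ge3\theta/4\}$.\\
  \uIf{some trial overflows}{delete its set $D$. \tcp*[f]{deletion step}}
  \uElseIf{$|S|>n/2$}{delete the set returned by Lemma~\ref{lem:bulk}. \tcp*[f]{deletion step}}
  \Else{increase $h_j$ by one for every $j\in E\setminus S$. \tcp*[f]{raise}}
  \If{there have been $T$ deletion steps, or at least $b$ elements have been deleted}{\Return the set of all deleted elements.}
}
Draw $n$ independent sets $A\sim p$, where $p_j=(h_j/2T)^2$, and evaluate $f$ on each.\\
\Return the largest independent set found (or $\emptyset$ if there is none).
\end{algorithm}

\begin{proof}
There are at most $2T$ iterations, each of at most two rounds, and then one final round. At the start of an iteration all levels are at most $T-1$, as Section~\ref{sec:parameters} requires. Each deletion preserves the rank, by Claim~\ref{clm:triangular} and Lemma~\ref{lem:bulk}. So the set of all deleted elements is redundant.

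\emph{Failure events.} Condition on the state at the start of an iteration. The iteration \emph{fails} if one of the following happens.
\begin{itemize}
\item We have $\rho>1/(4T)$, but no trial overflows. When $\rho>1/(4T)$, Lemma~\ref{lem:measure} shows that each trial overflows with probability at least $e^{-L}/(16T^2)$. So this failure has probability at most $e^{-n^4/16}\le n^{-2}$.
\item Some $j$ has $|\widehat\sigma_j-\sigma_j|>\theta/4$. By Lemma~\ref{lem:measure}, $\widehat\sigma_j$ has mean $\sigma_j$ and variance at most $e^L/N_1\le n^{-6}$. Chebyshev's inequality and a union bound give probability at most $n\cdot16n^{-6}/\theta^2\le256n^{-3}\le n^{-2}$.
\item More than $n/2$ elements are heavy, and the procedure of Lemma~\ref{lem:bulk} is called and returns fewer than $b/(1280T)$ elements. This has probability at most $n^{-2}$.
\end{itemize}
Some iteration fails with probability at most $6T/n^2\le6/n$. Assume that none does. Then, in each iteration, every element of $S$ is heavy and every other element has $\sigma_j\le\theta$.

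\emph{Progress by deletion.} An overflow deletes at least $s\ge b/T$ elements, and any other deletion step deletes at least $b/(1280T)$. So if the algorithm returns from inside the loop, it returns at least $b/1280$ elements.

\emph{Progress by contraction.} Otherwise there have been $T$ raises, and fewer than $b$ elements have been deleted. The potential starts at $0$, and deletions do not increase it because $f$ is monotone. At a raise no trial overflowed, so $\rho\le1/(4T)$, and Lemma~\ref{lem:raise} bounds the increase by $m/(2T)$. The final rates therefore satisfy $\Psi(p)\le m/2$.

More than $n-b$ elements survive to the end, and each raise omits at most $n/2$ of them. Their levels thus sum to at least $T(n/2-b)\ge0.499\,Tn$. By Cauchy--Schwarz,
\[
\mu:=\sum_{j\in E}p_j\ge\frac{(0.499\,Tn)^2}{4T^2n}\ge\frac n{17}.
\]
For $A\sim p$, Markov's inequality gives $\Pr[\nu(A)\ge m]\le1/2$, and Chebyshev's inequality gives $\Pr[|A|<\mu/2]\le4/\mu\le1/4$. So with probability at least $1/4$, evaluating $f(A)$ reveals an independent set of size at least $n/34-m\ge n/40$.

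The total probability of not achieving the claimed progress is at most $6/n+(3/4)^n\le1/2$.
\end{proof}

\subsection{Completing the Algorithm}

\begin{theorem}\label{thm:size}
For every $L\ge\max\{1,\ln n\}$, there is a zero-error algorithm, within budget, that finds a basis of any $n$-element matroid in $O(1+(n/L)^{1/3})$ expected rounds.
\end{theorem}

\begin{proof}
While the current size $n'$ is at least $1000L$, run Algorithm~\ref{alg:phase} with $b=n'/1000$, and contract or delete the set it returns. With probability at least $1/2$, this removes at least $\eta n'$ elements, for an absolute constant $\eta>0$. Hence the expected number of phases that start with $(1-\eta)^{i+1}n<n'\le(1-\eta)^in$ is at most $2$. The expected number of rounds in all phases is
\[
\sum_{i\ge0}O\Big(\big((1-\eta)^in/L\big)^{1/3}\Big)=O\big((n/L)^{1/3}\big).
\]
Once $n'<1000L$, take $\lceil L\rceil$ elements at a time. Query all subsets of them, contract a largest independent one, and delete the others. This finishes in at most $1000$ rounds.
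\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}]
Take $L=\max\{1,\ln n\}$, run $n$ independent copies of this algorithm in parallel, and stop when one finishes. By Markov's inequality, each copy finishes within twice its expected number of rounds with probability at least $1/2$.
\end{proof}

\section{The Dependence on Rank and Nullity}\label{sec:rank}

The goal of this section is the following refinement of Theorem~\ref{thm:size}.

\begin{theorem}\label{thm:rank}
Let $L\ge\max\{1,\ln n\}$, $1\le k\le n/2$, and $\ell=\ln(en/k)$. There is a zero-error algorithm, within budget, with the following property. On every $n$-element matroid whose rank or nullity is at most $k$, its expected number of rounds is
\[
O\Big(1+\min\big\{(k\ell^2/L)^{1/3},\ (k\ell/L)^{1/2}\big\}\Big).
\]
\end{theorem}

The cube root is the smaller term when $k\ge L\ell$. In the other range, two deterministic block procedures suffice.

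\begin{claim}\label{clm:blocks}
Let $1\le a\le2L$ be an integer, let the current matroid have $n'\le n$ elements, and put $n''=\max\{a,e^{-L/a}n'\}$. Each of the following can be done in one round within budget.
\begin{enumerate}
\item Find an independent set of size $a$, or a redundant set that omits at most $n''$ elements.
\item Find a redundant set of size $a$, or an independent set that omits at most $n''$ elements.
\end{enumerate}
\end{claim}

\begin{proof}
Let $g=a\lceil2e^{L/a}\rceil$. A set of size $g$ has at most $(eg/a)^a=e^{O(L)}$ subsets of size at most $a$. Also $a\lceil n'/g\rceil\le\max\{a,2an'/g\}\le n''$.

For item~1, split the ground set into $\lceil n'/g\rceil$ blocks of size at most $g$. In each block, query all subsets of size at most $a$. If no independent set of size $a$ appears, we have learned a basis of every block. The elements outside these bases form a redundant set, which omits at most $a\lceil n'/g\rceil$ elements.

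For item~2, split the ground set into $g$ blocks of size at most $\lceil n'/g\rceil$, some possibly empty. Query every prefix of every set obtained by removing fewer than $a$ blocks. The answers let us simulate the following loop, starting from the whole ground set. If the current set is independent, return it. Otherwise, record the last element of its shortest dependent prefix, and remove that element's block. Stop once $a$ elements have been recorded. The recorded elements are distinct, and each is spanned by elements that precede it. By induction along the order, they form a redundant set. If the loop returns earlier, its independent set omits at most $a\lceil n'/g\rceil$ elements.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
We run one algorithm for small rank and one for small nullity in parallel. Both use an integer $a\ge k/\ell$, for which $\ln(n/a)\le\ell-1+\ln\ell\le2\ell$. Recall that neither the rank nor the nullity ever increases.

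\emph{Case 1: $k<L\ell$.} Take $a=\lceil\sqrt{kL/\ell}\,\rceil$, so that $k/\ell\le a\le2L$. Apply item~1 of Claim~\ref{clm:blocks} repeatedly for small rank, and item~2 for small nullity. Once at most $a$ elements remain, finish by querying all subsets. The first outcome lowers the rank (respectively, the nullity) by $a$, so it occurs at most $k/a$ times. The second outcome occurs at most $1+2\ell a/L$ times. Since $\ell\le2L$, the total is $O(1+\sqrt{k\ell/L})$.

\emph{Case 2: $k\ge L\ell$.} Take $a=\lceil k/\ell\rceil$, so that $L\le a\le2k/\ell$. While the current size $n'$ is at least $1000a$, perform the following iteration, which takes $O((a/L)^{1/3})$ rounds.
\begin{itemize}
\item For small nullity, run Algorithm~\ref{alg:phase} with $b=a$. With probability at least $1/2$, it contracts at least $n'/40$ elements or lowers the nullity by at least $a/1280$.
\item For small rank, form $\lfloor n'/(2a)\rfloor$ disjoint blocks of size $2a$. On each block, run $n$ copies of the algorithm of Theorem~\ref{thm:size} for twice its expected round bound. With probability at least $1-n2^{-n}\ge1/2$, this finds a basis of every block; otherwise do nothing. If one of these bases has size at least $a$, contract it. If not, delete from every block the elements outside its basis, which removes at least $n'/4$ elements.
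\end{itemize}
In either algorithm, a successful iteration shrinks $n'$ by a constant factor or lowers the rank (respectively, the nullity) by $\Omega(a)$. The first can happen $O(1+\ln(n/a))=O(\ell)$ times and the second $O(k/a)=O(\ell)$ times. When $n'<1000a$, we finish with Theorem~\ref{thm:size}. The expected number of rounds is $O(\ell(a/L)^{1/3})=O((k\ell^2/L)^{1/3})$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:tradeoff}]
The case $n=2$ is trivial. For $n\ge3$, take $L=(\ln Q)/C_0\ge\ln n$. For every integer $1\le k\le n/2$, run $n$ copies of the algorithm of Theorem~\ref{thm:rank}, all in parallel, and stop when one finishes. Any output is a basis, whether or not its value of $k$ was correct. Markov's inequality, applied to the copies with the correct $k$, gives the probability bound. A round has $e^{O(L)}$ queries, which is at most $Q$ when $C_0$ is large enough.
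\end{proof}

\section{A Matching Lower Bound}\label{sec:lower}

We use the hidden partition of KUW, with part sizes in geometric progression. This choice produces the factors of $\ell$. In this section we only need $Q\ge\max\{n,3\}$, and we write $L=\ln Q$.

\begin{theorem}\label{thm:lower}
Let $1\le r\le n-1$, $k=\min\{r,n-r\}$, and $\ell=\ln(en/k)$. Even for partition matroids of rank $r$, finding a basis with probability $2/3$ requires $\Omega\big(1+\min\{(k\ell^2/L)^{1/3},(k\ell/L)^{1/2}\}\big)$ rounds.
\end{theorem}

Taking $r=\lfloor n/2\rfloor$ and polynomial $Q$ recovers the bound of KUW, which is the optimality statement in Theorem~\ref{thm:main}. We need the Chernoff bound for sampling without replacement.

\begin{fact}[Hoeffding~\cite{Hoe63}]\label{fact:tail}
Let $V$ be hypergeometric with mean $\mu$, and let $c>0$. The quantity $e^{c-\mu}(\mu/c)^c$ bounds $\Pr[V\le c]$ when $\mu\ge c$, and bounds $\Pr[V\ge c]$ when $\mu\le c$.
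\end{fact}

For $\mu=ce^x$, this quantity is $e^{-c(e^x-1-x)}$. If $|x|\ge y>0$, then
\begin{equation}\label{eq:tail}
e^x-1-x\ge e^{-y}-1+y\ge\tfrac13\min\{y,y^2\}.
\end{equation}

\subsection{The Hard Distribution}

Put
\[
z=\frac{L\ell}k,\qquad y=10\max\{z^{1/3},z^{1/2}\},\qquad H=\Big\lfloor\frac\ell{3y}\Big\rfloor .
\]
The claimed bound is $\Omega(1+\ell/y)$. At least one round is always necessary, since the matroid may consist of $r$ coloops in random positions and $n-r$ loops. So it suffices to assume $H\ge2$ and show that $H-2$ rounds are not enough.

Let $c=\lfloor k/(6H)\rfloor$. Since $\ell\le2L$, we have $z\le2L^2$, and so
\[
\frac k{6H}\ge\frac{ky}{2\ell}=\frac{Ly}{2z}\ge\frac{5L}{\sqrt z}\ge1 .
\]
It follows that $c\ge Ly/(4z)$. Because $\min\{y^2,y^3\}\ge100z$, we obtain
\begin{equation}\label{eq:capacity}
c\min\{y,y^2\}\ge25L .
\end{equation}

Define $n_0=c$ and $n_i=\lceil e^{2y}n_{i-1}\rceil$. By~\eqref{eq:capacity}, $1/c\le y$, so $e^{2y}\le n_i/n_{i-1}\le e^{2y}+y\le e^{3y}$. Consequently,
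\[
\sum_{i=1}^Hn_i\le Hc\,e^{3yH}\le\frac k6\cdot\frac{en}k<\frac n2 .
\]
Fix a set $U$ of $\sum_{i=1}^H n_i$ elements, and partition it uniformly at random into parts $P_1,\dots,P_H$ of the sizes given below. A subset of $U$ is independent if it exceeds the capacity of no part.
\begin{itemize}
\item If $k=r$, then $P_i$ has size $n_{H+1-i}$ and capacity $c$.
\item Otherwise $k=n-r$, and $P_i$ has size $n_i$ and capacity $n_i-c$.
\end{itemize}
In the first case, $U$ has rank $Hc\le r$ and nullity less than $n/2\le n-r$. In the second, it has nullity $Hc\le n-r$ and rank less than $n/2\le r$. In both cases we can add loops and coloops, at fixed positions, to obtain a partition matroid $\M$ of rank exactly $r$ on $n$ elements.

\subsection{One Part per Round}

\begin{claim}\label{clm:onepart}
Condition on $P_1,\dots,P_{i-1}$, and fix a set $A$. With probability at least $1-HQ^{-8}$, either $A$ exceeds the capacity of $P_i$, or $A$ is strictly below the capacity of every $P_j$ with $j>i$.
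\end{claim}

\begin{proof}
Let $U_i=P_i\cup\dots\cup P_H$. Each $P_j$ with $j\ge i$ is a uniformly random subset of $U_i$ of its prescribed size. By Fact~\ref{fact:tail}, \eqref{eq:tail}, and~\eqref{eq:capacity}, each estimate below fails with probability at most $e^{-25L/3}\le Q^{-8}$.

In the first construction, let $\tau=|A\cap U_i|/|U_i|$. If $\tau|P_i|\ge e^yc$, then $|A\cap P_i|>c$. Otherwise, every $j>i$ has $\tau|P_j|\le e^{-2y}\tau|P_i|<e^{-y}c$, and so $|A\cap P_j|<c$.

In the second construction, let $\tau=|U_i\setminus A|/|U_i|$. If $\tau|P_i|\le e^{-y}c$, then $|P_i\setminus A|<c$, so $A$ exceeds the capacity of $P_i$. Otherwise, every $j>i$ has $\tau|P_j|>e^yc$. Then $|P_j\setminus A|>c$, so $A$ is strictly below the capacity of $P_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
By averaging over the random bits, it suffices to consider a deterministic algorithm with $H-2$ rounds. Let $\M_i$ be obtained from $\M$ by dropping the capacity constraints of the parts after $P_i$. It is determined by $P_1,\dots,P_i$. Define the \emph{ideal run} to be the run in which the queries of round $i$ are answered according to $\M_i$.

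In the ideal run, the queries of round $i$ depend only on $P_1,\dots,P_{i-1}$. Whenever the conclusion of Claim~\ref{clm:onepart} holds for such a query, $\M_i$ and $\M$ give it the same answer. So the ideal run coincides with the real run except with probability $H^2Q^{-7}$.

The output of the ideal run depends only on $P_1,\dots,P_{H-2}$. Apply Claim~\ref{clm:onepart} to it with $i=H-1$. Except with probability $HQ^{-8}$, the output exceeds the capacity of $P_{H-1}$ or is strictly below that of $P_H$. In either case it is not a basis. Since $H\le n\le Q$, the algorithm succeeds with probability at most $2Q^{-5}<2/3$.
\end{proof}

This completes the proofs of Theorems~\ref{thm:main} and~\ref{thm:tradeoff}.

\appendix

\section{Missing Proofs in Section~\ref{sec:intro}}\label{app:applications}

\begin{proof}[Proof of Corollary~\ref{cor:applications}]
Write $\tau=(n/\log n)^{1/3}$.

For item~1, sort the elements by decreasing weight and compute the ranks of all prefixes in parallel. We use Theorem~\ref{thm:size} with $L=\ln n$ and $n$ copies per prefix. The elements at which the rank increases form the greedy basis, which has maximum weight.

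For item~2, we use Nelson's theorem~\cite{Nel18}: for $n\ge12$, at most $2^{n^3/4}$ matroids on a given $n$-element set are representable over some field. Run $n^3$ copies of the algorithm of Theorem~\ref{thm:size} in parallel. On a fixed matroid, all of them exceed twice the expected round bound with probability at most $2^{-n^3}$. Hence some fixed choice of the random bits works for all linear matroids. Partition matroids are linear, so Theorem~\ref{thm:lower} shows that items~1 and~2 are optimal.

For item~3, let $r^*$ be the size of a largest common independent set. Blikstad and Tu~\cite{BT25} show that, for $\varepsilon\in(0,1)$ and $0<\Delta\le n$, a common independent set of size at least $r^*-\varepsilon r^*-\Delta$ can be found with $O(n/(\varepsilon\Delta))$ maximum-weight basis computations. They also note that one round of $O(n^2)$ queries either enlarges a common independent set by one or certifies that it is largest. With $\Delta=\varepsilon n$ and $\varepsilon=(\tau/n)^{1/3}$, item~1 gives
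\[
O(\tau/\varepsilon^2+\varepsilon n)=O(n^{2/3}\tau^{1/3})=O(n^{7/9}/\log^{1/9}n)
\]
rounds.
\end{proof}

\end{document}
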